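# The Monge–Ampère obstacle problem for $-1<q<n$: sharp regularity, analytic continuation across the free boundary, and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study convex solutions of $\det D^2v=f\,v^q\chi_{\{v>0\}}$ for $-1<q<n$, the whole range in which strictly convex free boundaries exist. The free boundary is $C^{k+2,\alpha}$ if $f\in C^{k,\alpha}$. If $f$ is analytic, then $v^{(n-q)/(n+1)}$ continues analytically across it, and every analytic positively curved hypersurface is the free boundary of exactly one germ of solution. For $q=0$ it follows that the expansion of Huang–Tang–Wang converges, and that the Gálvez–Jiménez–Mira classification of isolated singularities holds in every dimension.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be open and convex. We consider convex functions $v\ge0$ with
$$\det D^2v=f\,v^q\chi_{\{v>0\}}\quad\text{in }\Omega .\tag{1}$$
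This means that the right side, taken to be $0$ where $v=0$, is the density of the measure $\mu_v(A)=|\partial v(A)|$. The coefficient $f=f(x)$ or $f=f(x,v,Dv)$ is positive and continuous. Put $K=\{v=0\}$ and $\Gamma=\Omega\cap\partial K$.

### Previous results

Let $q=0$ and let $K$ be compact with nonempty interior. Savin [S] proved that $\Gamma$ is $C^{1,1}$ and uniformly convex when $f\equiv1$. For $n=2$, Gálvez, Jiménez and Mira [GJM] proved analyticity and classified the isolated singularities of the dual equation.

Huang, Tang and Wang [HTW] proved in all dimensions that $\Gamma$ is smooth or analytic when $f(x)$ is. They also obtained an asymptotic expansion
$$u(r\theta)\sim r\sum_{i\ge0}\phi_i(\theta)\,r^{ni}\tag{2}$$
for the Legendre transform $u$ of $v$. They prove analyticity in $\theta$ only, and note that their argument does not reach the normal variable.

For $0<q<n$, Daskalopoulos and Lee [DL] proved smoothness when $n=2$ and $f\equiv1$. For $0\le q<n$, Jin, Tu and Xiong [JTX] proved that $\Gamma$ is $C^{2,\alpha}$ and uniformly convex near exposed points of $K$, when $|K|>0$ and $f(x)\in C^\alpha$. They also classified entire solutions with $f\equiv 1$ and $K$ unbounded. Away from exposed points, $\Gamma$ can be merely Lipschitz [JTX2].

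More recently, [JMSTX] treats isolated zeros and entire solutions with bounded $K$, and [HH] treats contact with $\partial\Omega$. All these works assume $q\ge0$.

### New results

Throughout, $-1<q<n$ and
$$\gamma=\frac{n+1}{n-q}>1,\qquad \nu=(n+1)(\gamma-1)=(q+1)\gamma,\qquad w=v^{1/\gamma}.$$
Call $x_0\in\Omega$ *admissible* if it is an extreme point of $K$ and $K\ne\{x_0\}$. If $K$ is compact and not a point, as in [HTW], then every point of $\Gamma$ is admissible (see §2). A hypersurface is *positively curved* if its second fundamental form is definite.

**Theorem 1.** Let $v$ solve (1). Near an admissible point the following hold.

- **(a)** If $f=f(x)\in C^{k,\alpha}$, with $k\ge0$ and $0<\alpha<1$, then $\Gamma$ is a positively curved $C^{k+2,\alpha}$ hypersurface.
- **(b)** If $f=f(x)\in C^\infty$, then $w|_{\{v>0\}}$ is $C^\infty$ up to $\Gamma$, with nonzero gradient.
- **(c)** If $f=f(x)$ is analytic, then $w|_{\{v>0\}}$ extends analytically across $\Gamma$.
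- **(d)** If $f=f(x,v,Dv)$ is smooth (analytic), then $\Gamma$ is smooth (analytic) and positively curved.

**Theorem 2.** Let $f(x,v,Dv)$ be analytic. Every germ of an analytic positively curved hypersurface is the free boundary of exactly one germ of a solution of (1). Every convex body with such a boundary is the zero set of a solution defined near the body, and this solution is unique near the body.

**Corollary 3.** Let $g>0$ be analytic on $\mathbb R^{2n+1}$. Consider germs at $0\in\mathbb R^n$ of convex functions $u$, with $u(0)=0$, that are not differentiable at $0$ and are $C^2$ solutions of $\det D^2u=g(x,u,Du)$ away from $0$.

1. The map $u\mapsto\partial u(0)$ is a bijection from these germs onto the convex bodies with analytic positively curved boundary.
2. The function $u(r\theta)$ is jointly analytic in $(r,\theta)$ up to $r=0$.
3. If $g=g(Du)$, then $u(r\theta)/r$ is analytic in $(r^n,\theta)$. Thus the series (2) converges to $u$ for small $r$.

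To my knowledge, the following points are new.

- All the results for $-1<q<0$, where the right side of (1) is unbounded.
- Analyticity of $\Gamma$ for $q\neq0$, and the sharp statement (a) for $k\ge1$.
- Analytic continuation across $\Gamma$, convergence of (2), and the two classifications. For $n\geq 3$ these are new even when $q=0$ and $f\equiv1$.

The range of $q$ is optimal. If $q\le-1$ and $K$ has interior, then $v^q\chi_{\{v>0\}}$ is not integrable near $\Gamma$, because $v\le C\operatorname{dist}(\cdot,K)$. If $q\ge n$, then Lemma 5, whose proof uses only $q>-1$, rules out extreme points of $K$ in $\Omega$.

Part (a) is also optimal. For every uniformly convex $\varphi\in C^{k+2,\alpha}$, the function $((x_n+\varphi(x'))^+)^\gamma$ solves (1) with $f=\gamma^n(\gamma-1)\det D^2\varphi\in C^{k,\alpha}$.

### Tools and credit

We use linear elliptic theory, John's lemma, the comparison principle, weak continuity of $\mu_v$, and the following three results (see [F]).

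- **(C1)** (Caffarelli.) Suppose the density of $\mu_v$ lies between two positive constants in a ball, and $\ell$ is a supporting affine function. Then $\{v=\ell\}$ is a point or has no extreme point in the ball.
- **(C2)** (Caffarelli.) Suppose convex functions $v_j$ converge locally uniformly to a strictly convex function, with densities locally bounded between positive constants. Then on each compact set, for large $j$, they are bounded in some $C^{1,\alpha_0}$. If the densities are bounded in $C^\alpha_{\rm loc}$, the same holds in $C^{2,\alpha}$.
- **(JCP)** (Jörgens–Calabi–Pogorelov.) An entire convex solution of $\det D^2Q=1$ is quadratic.

The normalization scheme follows Caffarelli, [S] and [JTX]. Lemma 4(i) is from [JTX], and the sets $S_z$ below are Macbeath regions. The equation for support functions of level sets also appears in [JMSTX]. The blow-up proofs of Schauder estimates follow Simon [Si]. Section 7 uses the parameter trick of [A], classical majorants, and Ovsyannikov's method of shrinking domains. Lemma 14 is a Fuchsian Cauchy–Kovalevskaya theorem in the spirit of Baouendi–Goulaouic and Gérard–Tahara.

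Negative exponents become accessible through the mass bound in Lemma 4(ii) and the operator (7), which replaces the Pogorelov estimates at the free boundary used in earlier work.

## 2. Affine compactness

After shrinking $\Omega$, a solution satisfies
$$\Lambda^{-1}v^q\chi_{\{v>0\}}\,dx\le\mu_v\le\Lambda v^q\chi_{\{v>0\}}\,dx.\tag{3}$$
This section uses only (3). Put $m=(n-q)/2$. Condition (3) is preserved by the rescalings
$$\tilde v(\xi)=v(x+T\xi)/z,\qquad |\det T|=z^m .\tag{4}$$

**Lemma 4.**

(i) If $O\subset\{0<v\le z\}$ is convex, then $|O|\le Cz^m$.

(ii) The upper bound in (3) implies
$$\mu_v(B_R\cap\{v\le z\})^{1+1/n}\le C(n,q)\,\Lambda R^{n-1}z^{q+1}.$$

(iii) Let $v_j$ satisfy (3) and converge locally uniformly in $\mathbb R^n$ to $v_\infty$. Then $v_\infty$ satisfies (3), and limits of free boundary points of $v_j$ are free boundary points of $v_\infty$.

*Proof.* (i) We may assume that $O$ is bounded and, by (4), that $z=1$ and $O\supset\overline B_R$ with $R^n\ge c|O|$. Let $q^+=\max(q,0)$. On $O$ we have $\mu_v\ge\Lambda^{-1}v^{q^+}dx$. For small $c$, the function $\Phi=c|x|^{2n/(n-q^+)}$ satisfies $\det D^2\Phi\le\Lambda^{-1}\Phi^{q^+}$. If $R$ is large, then $\Phi>v$ on $\partial B_R$. The comparison principle on $B_R\cap\{v>\Phi\}$ then shows that this set is empty. But it contains $0$.

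(ii) Let $A=B_R\cap\{v\le z\}$. Since $\mu_v$ is absolutely continuous, $Dv$ pushes $\mu_v|_A$ to Lebesgue measure on $\partial v(A)$. Hence
$$c\,|\partial v(A)|^{1+1/n}\le\int_{\partial v(A)}|p|\,dp=\int_A|Dv|\,d\mu_v\le\Lambda\sum_i\int_{A\cap\{v>0\}}|v_i|\,v^q\,dx .$$
On each line parallel to $e_i$, the function $v$ has at most two intervals of monotonicity. So the integral along that line is at most $2z^{q+1}/(q+1)$.

(iii) Weak convergence gives (3) on $\{v_\infty>0\}$. By (ii), $\mu_{v_\infty}(B_R\cap\{v_\infty<z\})\to0$ as $z\to0$, so the zero set carries no mass.

Suppose free boundary points $x_j$ converged to an interior point of $\{v_\infty=0\}$. Then open half-balls of fixed radius centred at $x_j$ would lie in $\{0<v_j\le o(1)\}$, contradicting (i). ∎

For $z>v(x)$ define the symmetric convex set
$$S_z(x)=\{\xi:\ x\pm\xi\in\Omega,\ v(x\pm\xi)<z\}.$$
If $x\in\Gamma$, then $S_{Nz}(x)\subset NS_z(x)$ for $N\ge1$ by convexity. Also $|S_z(x)|\le Cz^m$, by Lemma 4(i) applied to half of $x+S_z(x)$.

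**Lemma 5.** There is $C_0(n)$ such that, if $3v(x)\le z$ and $x+C_0S_z(x)\Subset\Omega$, then $|S_z(x)|\ge cz^m$.

*Proof.* Choose $T$ with $B_{1/\sqrt n}\subset T^{-1}S_z(x)\subset B_1$, and set $\tilde v(\xi)=v(x+T\xi)/z$. This function satisfies the upper bound in (3) with constant $\kappa\Lambda$, where $\kappa=(\det T)^2z^{-2m}$. Let $R=n+2$, $C_0=2R\sqrt n$ and $D=B_R\cap\{\tilde v<R\}$.

We claim that the convex envelope of $\tilde v|_{\partial D}$ is at least $1/2$ at $0$. Otherwise there is a convex combination $0=\sum_{i=1}^{n+2}\lambda_i\xi_i$ with $\xi_i\in\partial D$ and $\sum\lambda_i\tilde v(\xi_i)<1/2$. We may assume $\lambda_1\ge1/R$. Then $\tilde v(\xi_1)<R$, so $|\xi_1|=R$. Since $-\lambda_1\xi_1=\sum_{i>1}\lambda_i\xi_i$, convexity gives
$$\tilde v(\pm\lambda_1\xi_1)<\tfrac12+\tilde v(0)<1.$$
This contradicts $|\lambda_1\xi_1|\ge1$.

So there is an affine $\ell$ with $\ell\le\tilde v$ on $\partial D$ and $\ell(0)\ge\tilde v(0)+1/6$. It follows that $\partial\tilde v(D)$ contains a ball of radius $1/(6R)$. Lemma 4(ii) now gives $\kappa\ge c$. ∎

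We use two settings.

- **(L)** $x_0$ is admissible, $x$ is near $x_0$, and $z$ is small. Since $x_0$ is extreme, $\operatorname{diam}S_z(x)\to0$ as $(x,z)\to(x_0,0)$.
- **(G)** $\Omega=\mathbb R^n$, $v\not\equiv0$, $K$ is unbounded, and $x,z$ are unrestricted. No sublevel set contains a line, since that would force $\mu_v=0$. So every $S_z(x)$ is bounded.

In both settings Lemma 5 applies whenever $3v(x)\le z$.

**Lemma 6.** In either setting, let $x\in\Gamma$.

(i) $(1+c)S_z(x)\subset S_{3z}(x)$.

(ii) Let $H$ be a closed half-space with $x\in\partial H$ whose interior misses $K$. Then $H\cap\{v\le z\}\subset x+CS_z(x)$.

*Proof.* (i) Let $\xi\in S_z(x)$. Taking midpoints with $x-\xi$ gives
$$S_{3z}(x+\xi)\subset2S_{2z}(x)\subset4S_z(x).$$
The first and last sets are symmetric and convex, and have comparable volumes. Hence $S_{3z}(x+\xi)\supset cS_z(x)$, so $v(x+(1+c)\xi)<3z$.

(ii) Let $x^*\in H\cap\{v\le z\}$. The interior of the convex hull of $x^*$ and $H\cap(x+S_z(x))$ lies in $\{0<v\le z\}$. Its volume is therefore at most $Cz^m\le C|S_z(x)|$. In coordinates where $S_z(x)$ is comparable to a unit ball, this bounds $|x^*-x|$. ∎

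Iterating (i) gives an $\varepsilon>0$ with
$$S_{\theta z}(x)\subset C\theta^\varepsilon S_z(x)\qquad(0<\theta\le1).\tag{5}$$
Letting $z\to0$ in (ii), we find that every supporting hyperplane of $K$ at $x$ meets $K$ only at $x$. In particular $K$ has nonempty interior. If $K$ is compact and not a point, each exposed face contains an extreme point and so reduces to that point. Thus all of $\Gamma$ is admissible.

A *normalized rescaling at $(x,z)$*, for $x\in\Gamma$, is a function (4) with $B_c\subset T^{-1}S_z(x)\subset B_C$. It exists because $|S_z(x)|\approx z^m$.

If $v(x)=z>0$, let $\bar x$ be the point of $K$ nearest to $x$. We call a normalized rescaling at $(\bar x,z)$ the *rescaling attached to $x$*. By Lemma 6(ii), the point $\xi=T^{-1}(x-\bar x)$ satisfies
$$|\xi|\le C,\qquad\tilde v(\xi)=1.\tag{6}$$

**Lemma 7.**

(i) Let $v_j$ be normalized rescalings at $(x_j,z_j)$, with $z_j\to0$ in setting (L). A subsequence converges locally uniformly in $\mathbb R^n$ to a function satisfying (3) and (G).

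(ii) In setting (G), $v$ is strictly convex in $\{v>0\}$.

(iii) In both settings, $\partial v(x)=\{0\}$ for $x\in\Gamma$.

*Proof.* (i) By Lemma 6(i), for each $k$ and large $j$ we have $v_j<3^k$ on $B_{c(1+c)^k}$. So a subsequence converges. By Lemma 4(iii), the limit satisfies (3) and has $0$ as a free boundary point. Its zero set is unbounded, since the convex sets $\{v_j=0\}$ contain $0$ and their diameters are infinite or tend to infinity.

(ii) Let $\ell$ support $v$ at a point $x$ with $v(x)>0$, and let $Z=\{v=\ell\}$. Suppose $Z$ contains a ray $x+\mathbb R_+e$. Then $\ell$ is nondecreasing and $v-\ell$ is everywhere nonincreasing in the direction $e$.

Fix a small ball $B$ about $x$ and let $O_N=B+[0,N]e$. On $O_N$ we have $0\le v-\ell\le C$ and $c\le v\le CN$, so $\mu_{v-\ell}\ge cN^{-1}dx$. Comparison with a quadratic polynomial gives $N^{-1}|O_N|^2\le C$. This fails for large $N$, since $|O_N|\ge cN$.

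So $Z$ is compact, and it has an extreme point where $v>0$. By (C1), $Z$ is a point.

(iii) Suppose $0\ne p\in\partial v(x)$. Then $v(x+sp)/s$ has a positive limit as $s\downarrow0$. Rescale at $(x,z_j)$, where $z_j=v(x+s_jp)$ and $s_j\downarrow0$. The vectors $T_j^{-1}s_jp$ are bounded by Lemma 6(ii). A limit $\xi$ of them satisfies $v_\infty(s\xi)=s$ for all $s>0$, contradicting (ii). ∎

## 3. A Liouville theorem

For $q\ge0$ the next theorem is due to [JTX], with a different proof.

**Theorem 8.** Let $v$ satisfy (G) and solve (1) with constant $f$. Let $-e_n$ be a recession direction of $K$. Then $w=(a_0x_n+Q(x'))^+$, where $a_0>0$ and $Q$ is a quadratic polynomial with $D^2Q>0$.

*Proof.* Put $e=e_n$, $a=q+1$ and $G=\{v>0\}$. The set $G$ is connected, since $K$ contains no line. By Lemma 7(ii) and interior regularity, $v$ is smooth in $G$. We have $v_e\ge0$, and strict convexity gives $v_e>0$ in $G$. With $(v^{ij})=(D^2v)^{-1}$, define
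$$\mathcal Lg=v\,v^{ij}g_{ij}+(q+2)\,v^{ij}v_ig_j-n\,v\,\frac{g_e}{v_e},\qquad P=\frac{v^{ij}v_iv_j}{v},\qquad\psi=\frac{v_e^{\,n+1}}{v^{a}}.\tag{7}$$
From $v^{ij}v_{eij}=qv_e/v$ and $v^{ij}v_iv_{ej}=v_e$ we obtain
$$\mathcal Lv^\theta=\theta(\theta+a)Pv^\theta,\qquad\mathcal L(v_e^{n+1})=2(n+1)a\,v_e^{n+1}.\tag{8}$$
In $\mathcal L\psi$ the cross term is $2v\,v^{ij}(v_e^{n+1})_i(v^{-a})_j=-2(n+1)a\psi$. Hence
$$\mathcal L\psi=0 .$$
By Lemma 7(iii), $\psi=o(v^{-a})$ as $v\to0$, locally uniformly. We will show that $\psi$ is constant.

Since $\mathcal Lv^{-a}=0$, subtracting $\delta v^{-a}$ and letting $\delta\to0$ gives the following maximum principle. Let $D$ be bounded and open. If $\mathcal L\phi\ge0$ in $D\cap G$, $\phi\le0$ on $\partial D\cap G$, and $\phi^+=o(v^{-a})$, then $\phi\le0$ in $D\cap G$.

Both $\mathcal L$ and $P$ are invariant under (4) when $e$ is replaced by $T^{-1}e/|T^{-1}e|$, while $\psi$ is multiplied by a constant. In Steps 1–3 we replace $v$ by any normalized rescaling, and fix a point $A$ with $v(A)=1$ and $|A|\le C$. The constants do not depend on the rescaling.

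*Step 1: coefficient bounds.* Let $x\in B_2\cap G$, and take the rescaling $\tilde v$ attached to $x$, with matrix $T$. At the point $\xi$ of (6) we have $D^2\tilde v\approx I$ and $|D\tilde v|\approx\tilde v_{\tilde e}\approx1$, where $\tilde e$ is the rescaled unit direction. This follows by compactness from Lemma 7 and (C2), because every limit satisfies (G) and has $-\lim\tilde e$ as a recession direction. In the same way $\psi(A)\approx1$.

Convexity gives $cS_1(\bar x)\subset S_1(0)$, and $v\le C$ on $B_2$. So (5) yields $\|T\|\le Cv(x)^\varepsilon$. Let $g=|x-x_*|^2$ with $x_*\in B_2$. Computing in the rescaled coordinates, we get in $B_2\cap G$
$$P\approx1,\qquad|\mathcal Lg|+|v^{ij}v_ig_j|\le Cv^\varepsilon .$$
Together with (8), this gives
$$\mathcal L(gv^{-\mu})\le Cv^{\varepsilon-\mu}\qquad(0\le\mu\le a).\tag{9}$$
Decrease $\varepsilon$ so that $a/\varepsilon$ is not an integer.

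*Step 2: $\psi\le C\psi(A)$ in $B_1\cap G$.* Suppose $\psi\le C_1v^{-\mu}$ in $B_{r+\delta}\cap G$, where $r+\delta\le2$, $0<\mu\le a$ and $\mu\ne\varepsilon$. This holds initially with $\mu=a$. Put
$$b=v^{\varepsilon-\mu}\quad\text{if }\mu>\varepsilon,\qquad b=\sup_{B_2}v^{\varepsilon-\mu}-v^{\varepsilon-\mu}\quad\text{if }\mu<\varepsilon.$$
In both cases $b\ge0$ and $\mathcal Lb\le-cv^{\varepsilon-\mu}$.

Let $x_*\in B_r\cap G$. By (9), $C_1\delta^{-2}gv^{-\mu}+C_2b$ is a supersolution for large $C_2$. It dominates $\psi$ on $\partial B_\delta(x_*)\cap G$. The maximum principle gives $\psi(x_*)\le C_2b(x_*)$. So each step lowers $\mu$ by $\varepsilon$, or gives a constant bound. We finish after $\lceil a/\varepsilon\rceil$ steps, with $\delta=1/\lceil a/\varepsilon\rceil$.

*Step 3: if $\phi\ge0$ and $\mathcal L\phi=0$ in $G$, then $\phi\ge c\phi(A)$ in $B_1\cap G$.* Let $x_*\in B_1\cap G$. For large $C_3$, the function $\beta=\frac12-g+C_3v^\varepsilon$ is a subsolution. Define $z_0$ by $C_3z_0^\varepsilon=\frac12$.

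The interior Harnack inequality gives $\phi\ge c\phi(A)$ on $\overline B_2\cap\{v\ge z_0\}$, with $c$ uniform by compactness. Let $D=B_1(x_*)\cap\{v<z_0\}$. On $\overline D$ we have $\beta\le1$, and $\beta\le0$ where $|x-x_*|=1$. Hence $\phi\ge c\phi(A)\beta$ in $D\cap G$. Since $\beta(x_*)\ge\frac12$, the claim follows.

*Step 4: conclusion.* Apply Steps 2 and 3 to rescalings at $(x_1,Z)$, with $x_1\in\Gamma$ fixed and $Z\to\infty$. By (5), the ellipsoids $E_Z=x_1+T_ZB_1$ exhaust $\mathbb R^n$. Let $A_Z$ be the reference points in the original coordinates. Then
$$\sup_{E_Z\cap G}\psi\le C\psi(A_Z)\le C\inf_{E_Z\cap G}\psi,$$
so $\psi$ is bounded. Step 3 applied to $\psi-\inf\psi$ and to $\sup\psi-\psi$ shows that $\psi(A_Z)$ tends both to $\inf\psi$ and to $\sup\psi$.

So $\psi=(\gamma w_n)^{n+1}$ is constant. Every vertical line meets $G$, so $w=(a_0x_n+Q(x'))^+$ with $Q$ convex on $\mathbb R^{n-1}$. By (1), $\det D^2Q$ is a positive constant. Now apply (JCP). ∎

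## 4. The linear model

Let $\mathbb H=\mathbb R^{n-1}\times(0,\infty)$, with points $(y,t)$. Let $\mathcal C^\alpha$ be the Hölder space for the distance $|y-y'|+|\sqrt t-\sqrt{t'}|$, with seminorm $[\cdot]_\alpha$. Put
$$\mathbf D\phi=(D_y^2\phi,\ \phi_t,\ \sqrt t\,D_y\phi_t,\ t\phi_{tt}).$$
We say $\phi\in\mathcal C^{2+\alpha}$ if $\phi$ is $C^2$ for $t>0$ and $\phi,D_y\phi,\mathbf D\phi\in\mathcal C^\alpha$. Then $\phi$ and $D_y\phi$ are locally Lipschitz for this distance. Also $t\phi_{tt}=0$ at $t=0$, since $\phi_t$ is bounded.

For $X=(y_0,t_0)\in\mathbb H$ and a fixed $c>0$, let
$$W_X=\{|y-y_0|\le c\sqrt{t_0},\ t_0/2\le t\le2t_0\}.$$
Two points can be joined by a chain of such boxes that goes up to height $\max(t,t',|y-y'|^2)$, then across, then down. The chain uses boundedly many boxes at each dyadic height. Summing oscillations along it gives two facts.

- **(W1)** $[g]_\alpha\le C\sup_X[g]_{\alpha;W_X}$. The same holds locally, after shrinking the domain.
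- **(W2)** If $\operatorname{osc}_{W_X}g\le\max(1,t_0^{\beta/2})$ for all $X$, then $|g-g(0,1)|\le C(1+|y|^\beta+t^{\beta/2}+|\log t|)$.

Let $L_0=t\partial_t^2+\nu\partial_t+a^{ij}\partial_{y_iy_j}$, with $(a^{ij})$ constant and positive definite.

**Lemma 9.** Suppose $L_0\phi$ is constant in $\mathbb H$ and, for some $\beta\in(0,1)$,
$$|D_y^2\phi|+|\phi_t|\le C(1+|y|^\beta+t^{\beta/2}+|\log t|).$$
Then $D_y^2\phi$ and $\phi_t$ are constant.

*Proof.* We may assume $a^{ij}=\delta^{ij}$. The function $\phi_t$ is annihilated by $L_1=L_0+\partial_t$, and so is its odd part $g$ with respect to $y_1$. Fix $b\in(\beta,1)$ and set $r=(|y|^2+4t)^{1/2}$. Then
$$L_1t^{-\nu}=0,\qquad L_1r^b\le Cr^{b-2},\qquad L_1y_1^b=-b(1-b)y_1^{b-2}.$$
So $\Psi=t^{-\nu}+r^b+Ny_1^b$ is a supersolution in $\{y_1>0\}$ for large $N$. We have $g=0$ on $\{y_1=0\}$, and $g/\Psi\to0$ as $t\to0$ or $r\to\infty$. Thus $|g|\le\delta\Psi$ for every $\delta>0$, so $g=0$.

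The same argument applies to every hyperplane in $y$-space, so $\phi_t$ depends only on $t$. Then $\phi_t=c_1+c_2t^{-\nu}$, and the growth bound forces $c_2=0$. Finally $D_y^2\phi$ is harmonic in $y$ with sublinear growth, so it is constant. ∎

For $R\ge2$ put
$$V_R=\{|y|\le R,\ 1/R\le t\le R\},\qquad|\phi|_R=\sup_{V_R}(|D_y^2\phi|+|\phi_t|).$$
Suppose $\phi$ and $D_y\phi$ vanish at $(0,1)$, and
$$t\phi_{tt}+b\phi_t+a^{ij}\phi_{ij}=Jg\quad\text{on }V_{2R},$$
where $a^{ij},b,J$ are bounded in $C^\alpha$, $(a^{ij})\approx I$ and $J\approx1$. Integrating the equation over $\{0\}\times[1,2]$, with an integration by parts in the first term, shows that $|g|\le C|\phi|_2$ at some point. The interior Schauder estimate then gives
$$\|\phi\|_{C^{2,\alpha}(V_R)}+\sup_{V_R}|g|\le C_R\big(|\phi|_{2R}+[g]_{C^\alpha(V_{2R})}\big).\tag{10}$$

**Lemma 10.** If $\phi\in\mathcal C^{2+\alpha}$ has compact support in $\overline{\mathbb H}$, then $[\mathbf D\phi]_\alpha\le C[L_0\phi]_\alpha$.

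*Proof.* Let $M(\phi)=\sup_Xt_0^{-\alpha/2}\operatorname{osc}_{W_X}(D_y^2\phi,\phi_t)$. Let $p$ be the sum of a quadratic polynomial in $y$ and a multiple of $t$ that matches $\phi,D_y\phi,D_y^2\phi,\phi_t$ at $(0,1)$. By (W2) and (10),
$$\|\phi-p\|_{C^{2,\alpha}(V_R)}\le C_R\big(M(\phi)+[L_0\phi]_\alpha\big).$$
Using translations in $y$, the scaling $(y,t)\mapsto(\lambda y,\lambda^2t)$, and (W1), we get $[\mathbf D\phi]_\alpha\le C(M(\phi)+[L_0\phi]_\alpha)$.

It remains to exclude a sequence with $M(\phi_j)=1$ and $[L_0\phi_j]_\alpha\to0$. After translating and scaling, the oscillation on $W_{(0,1)}$ is at least $1/2$. A $C^2_{\rm loc}$ limit of $\phi_j-p_j$ then contradicts Lemma 9. ∎

## 5. Support functions and the $C^{2,\alpha}$ estimate

Let $x_0$ be admissible. We assume either that $f=f(x)\in C^{k,\alpha}$, or that $f=f(x,v,Dv)$ is smooth. In the second case we put $k=\infty$ and $\alpha=\min(\frac12,\gamma-1)$.

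Choose affine coordinates with $x_0=0$, $K\cap\{x_n\ge0\}=\{0\}$, and $-\rho e_n\in\operatorname{int}K$ for some $\rho>0$.

Let $v_j\to v_\infty$ be as in Lemma 7(i). The coefficient in the equation for $v_j$ is
$$f(x_j+T_j\xi,\ z_jv_j,\ z_jT_j^{-\top}Dv_j).$$
Here $T_j\to0$ by (5). Also $z_jT_j^{-1}\to0$, because Lemma 7(iii) gives $v(x+\xi)=o(|\xi|)$ uniformly for $x\in\Gamma$ near $0$. So $v_\infty$ solves (1) with a constant coefficient.

By (C2), applied repeatedly if $f$ depends on $Dv$, the $v_j$ are bounded in $C^{2,\alpha}_{\rm loc}(\{v_\infty>0\})$. Using the rescalings attached to points, we conclude that $v$ is locally $C^{2,\alpha}$, with $D^2v>0$, in $\{v>0\}$ near $0$. Moreover $v_n>0$ there, because $x-\rho e_n\in K$.

Hence
$$x\mapsto(y,t)=(D_{x'}v/v_n,\ w)$$
is a $C^{1,\alpha}$ diffeomorphism of that set onto an open subset of $\mathbb H$. Put $h(y,t)=x\cdot(y,1)$. This is the support function of $\{w\le t\}$ in the direction $(y,1)$.

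Its domain contains $\{|y|\le r,\ 0<t\le r\}$ for small $r\le 1$. Indeed, the maximum points of $x\cdot(y,1)$ on $\{w\le t\}$, within a small closed ball, tend to $0$ as $(y,t)\to0$. We have
$$x=(D_yh,\ h-y\cdot D_yh),\qquad Dw=(y,1)/h_t .\tag{11}$$

With $z=t^\gamma$, the Jacobians of $x$ and of $Dv=(y,1)/h_z$ with respect to $(y,z)$ are $h_z\det D_y^2h$ and $-h_{zz}h_z^{-n-1}$. So (1) reads $-h_{zz}=fz^qh_z^{n+2}\det D_y^2h$. In the variable $t$ this is
$$th_{tt}-(\gamma-1)h_t+F\,h_t^{n+2}\det D_y^2h=0,\qquad F=\gamma^{-n}f\Big(x,\ t^\gamma,\ \gamma t^{\gamma-1}\frac{(y,1)}{h_t}\Big).\tag{12}$$

For $X=(y_0,t_0)$ set
$$\lambda=t_0h_t(X),\qquad A_X=\big(\lambda\,D_y^2h(X)^{-1}\big)^{1/2},\qquad\Phi_X(y,t)=(y_0+A_Xy,\ t_0t).$$
Define the *normalization* of $h$ at $X$, and the model function, by
$$h_X=\lambda^{-1}\big[h\circ\Phi_X-h(X)-D_yh(X)\cdot A_Xy\big],\qquad\Pi=\tfrac12|y|^2+t-1 .$$
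The functions $h_X$ and $\Pi$ agree at $(0,1)$, and so do their derivatives $D_y$, $D_y^2$ and $\partial_t$. The function $\Pi$ solves (12) with $F=\gamma-1$. The function $h_X$ solves it with a coefficient $F_X$ that is a constant multiple of $F\circ\Phi_X$.

**Lemma 11.** As $t_0\to0$, uniformly for $|y_0|\le r$, the functions $h_X$ are bounded in $C^{2,\alpha}_{\rm loc}(\mathbb H)$ and converge to $\Pi$ in $C^2_{\rm loc}(\mathbb H)$.

*Proof.* Given $X_j=(y_j,t_j)$ with $t_j\to0$, let $v_j$ be the rescalings attached to the points $x(X_j)$. Composing with orthogonal maps, we arrange that $T_je_n$ is a positive multiple of $e_n$. Since $\bar x_j-[0,\rho]e_n\subset K$ and $T_j\to0$, the vector $-e_n$ is a recession direction for any limit $v_\infty$.

By Theorem 8, the map $x\mapsto(y,t)$ for $v_\infty$ is a diffeomorphism onto $\mathbb H$. The support function $h_\infty$ is $t/a_0$ plus a uniformly convex quadratic in $y$. By (11), the support functions $h_j$ of $v_j$ converge to $h_\infty$ in $C^2_{\rm loc}$, with $C^{2,\alpha}_{\rm loc}$ bounds.

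Because $T_j$ preserves the direction $e_n$, the function $h_j$ is obtained from $h(y,t_jt)$ by an affine change of $y$, multiplication by a constant, and addition of an affine function of $y$. So $h_{X_j}$ is, up to an orthogonal change of $y$, the normalization of $h_j$ at a point $(\tilde y_j,1)$. The points $\tilde y_j$ are bounded, by (6). Every normalization of $h_\infty$ equals $\Pi$, and the lemma follows. ∎

**Proposition 12.** Near the origin of $\overline{\mathbb H}$ we have $h\in\mathcal C^{2+\alpha}$, $h_t\approx1$ and $D_y^2h\approx I$.

*Proof.* Iterating Lemma 11 over dyadic heights gives, for each $\eta>0$,
$$h_t^{\pm1}+|(D_y^2h)^{\pm1}|\le C_\eta t^{-\eta}.\tag{13}$$
Hence $\|A_X\|\le Ct_0^{1/2-\eta}$. By (11), on each $V_R$ the Lipschitz constant of $x\circ\Phi_X$ is $O(t_0^{1/2-\eta})$, and that of $(v,Dv)\circ x\circ\Phi_X$ is $O(t_0^{\gamma-1-\eta})$. Also $F_X\to\gamma-1$ by Lemma 11. Therefore, for small $t_0$,
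$$[F_X]_{C^\alpha(V_R)}\le C_Rt_0^{\beta/2}\tag{14}$$
with $\beta=\alpha/2$. If (13) holds with $\eta=0$, then (14) holds with $\beta=\alpha$.

Let $J_X=(\partial_th_X)^{n+2}\det D_y^2h_X$. The difference $\phi=h_X-\Pi$ satisfies
$$t\phi_{tt}-(\gamma-1)\phi_t+(\gamma-1)(J_X-1)=J_X\,(\gamma-1-F_X).\tag{15}$$
By the mean value formula, the left side is a linear operator in $\phi$ to which (10) applies. As $t_0\to0$, its coefficients converge to those of $L_0=t\partial_t^2+\nu\partial_t+(\gamma-1)\Delta_y$.

Put $\omega(X)=|h_X-\Pi|_2$. Work in a region $\{|y|<r,\ 0<t<t_*\}$ where $\omega\le1/2$. We claim that (14) implies
$$\omega\le C\Theta,\qquad\text{where }\Theta(y,t)=\Big(\frac{t^{1/4}}{r-|y|}\Big)^{2\beta}.$$

Suppose not. Then $M_\delta=\sup\omega/(\Theta+\delta)\to\infty$ as $\delta\to0$. Choose $X=X_\delta$ where the ratio is at least $M_\delta/2$, and let $\epsilon=\omega(X)$. Then $\Theta(X)\le2\epsilon/M_\delta$. It follows that
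$$t_0\to0,\qquad t_0^{\beta/2}=o(\epsilon),\qquad\|A_X\|\le Ct_0^{1/4}=o(r-|y_0|).$$
For $Y=(y,t)$ in a fixed compact subset of $\mathbb H$ and small $\delta$, the choice of $X$ therefore gives
$$\omega(\Phi_X(Y))\le4\epsilon\max(1,t^{\beta/2}).$$

The normalization of $h$ at $\Phi_X(Y)$ is that of $h_X$ at $Y$, up to an orthogonal change of $y$. Since $h_X\to\Pi$, we obtain
$$\operatorname{osc}_{W_Y}(D_y^2h_X,\partial_th_X)\le C\epsilon\max(1,t^{\beta/2}),$$
where we take $c=1$ in $W_Y$, and $C$ does not depend on the compact set.

By (W2), (10), (14) and (15), a subsequence of $(h_X-\Pi)/\epsilon$ converges in $C^2_{\rm loc}$ to a function $\phi$ satisfying the hypotheses of Lemma 9. Since $D_y^2\phi$ and $\phi_t$ vanish at $(0,1)$, they vanish identically. This contradicts $|\phi|_2=1$ and proves the claim.

So $\omega\le Ct^{\alpha/4}$ for $|y|\le r/2$. This is summable over dyadic heights, so (13) holds there with $\eta=0$. Applying the claim again, with $\beta=\alpha$ and smaller $r$, gives $\omega\le Ct^{\alpha/2}$. A finite chain of boxes then gives $|h_X-\Pi|_4\le Ct_0^{\alpha/2}$, and (10) gives
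$$\|h_X-\Pi\|_{C^{2,\alpha}(V_2)}\le Ct_0^{\alpha/2}.$$
Scaling back, $[\mathbf Dh]_{\alpha;W_X}\le C$, with $c$ small in $W_X$. Now apply (W1). ∎

Letting $t\to0$ in (11), we see that near $0$ the set $\Gamma$ is the graph $x_n=-h_0^*(x')$. Here $h_0=h(\cdot,0)$ is uniformly convex and $h_0^*$ is its Legendre transform. So $\Gamma$ is positively curved and as regular as $h_0$. This proves Theorem 1(a) for $k=0$.

At $t=0$, equation (12) gives
$$F\,h_t^{n+1}\det D_y^2h=\gamma-1.\tag{16}$$
Thus $h_1=h_t(\cdot,0)$ is determined by $h_0$.

## 6. Higher regularity

Let $k\ge1$. Put $\sigma=t^{\gamma-1}$, so that $t^\gamma=t\sigma$, and write (12) as
$$th_{tt}+E(y,t,\sigma,h,D_yh,h_t,D_y^2h)=0.\tag{17}$$
The derivatives of $E$ of order at most $k$, evaluated along $h$, belong to $\mathcal C^\alpha$. For $f=f(x)$, this holds because $x(y,t)$ is Lipschitz for our distance and $E$ is polynomial in $(h_t,D_y^2h)$. For smooth $f(x,v,Dv)$, it holds because $\sigma\in\mathcal C^\alpha$.

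Let $L$ be the linearization of (17) at $h$. By (16), the coefficient of $\partial_t$ in $L$ at $t=0$ is
$$-(\gamma-1)+(n+2)(\gamma-1)=\nu.$$
Let $L_0$ be obtained by freezing the coefficients of $\partial_t$ and $D_y^2$ at the origin and dropping the lower order terms. For $\phi\in\mathcal C^{2+\alpha}$ supported in $Q_r=\{|y|\le r,\ 0\le t\le r^2\}$, we have $[(L-L_0)\phi]_\alpha\le Cr^\alpha[\mathbf D\phi]_\alpha$. For small $r$, Lemma 10 therefore gives
$$\|\phi\|_{\mathcal C^{2+\alpha}}\le C\|L\phi\|_{\mathcal C^\alpha}.\tag{18}$$
The same holds for operators of this form whose coefficients obey a fixed $\mathcal C^\alpha$ bound and are uniformly close to those of $L$.

We show by induction that $D_y^jh\in\mathcal C^{2+\alpha}$ near the origin for $j\le k$. Assume this for all orders up to $j<k$. Let $\phi$ be a difference quotient in $y$ of $D_y^jh$.

- If $j=0$, then $\phi$ solves an equation whose coefficients are averages of first derivatives of $E$. They are bounded in $\mathcal C^\alpha$ and converge uniformly to those of $L$. The right side is bounded in $\mathcal C^\alpha$.
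- If $j\ge1$, then $LD_y^jh=R_j$. Here $R_j$ is a polynomial in derivatives of $E$ of order at most $j$, and in $y$-derivatives of $(h,D_yh,h_t,D_y^2h)$ of order less than $j$. So $L\phi$ is bounded in $\mathcal C^\alpha$.

Apply (18) to $\chi\phi$, where $\chi$ is a cutoff. The commutator involves only $\phi$, $D_y\phi$ and $t\phi_t$, which are bounded in $\mathcal C^\alpha$ by the induction hypothesis. This completes the induction. If $k=\infty$, the cutoffs can be chosen so that all orders are covered on one neighbourhood.

Hence $h_0\in C^{k+2,\alpha}$. This proves (a) and the smooth case of (d).

For (b), multiply (12) by $h_t^{-n-2}$ to get
$$(t\partial_t+\nu)\,h_t^{-n-1}=(n+1)F\det D_y^2h.$$
Since $h_t^{-n-1}$ is bounded,
$$h_t^{-n-1}(y,t)=(n+1)\int_0^1(F\det D_y^2h)(y,st)\,s^{\nu-1}ds .$$
When $f=f(x)$, the integrand contains no $t$-derivative of $h$. So if all $D_y^i\partial_t^jh$ with $j\le l$ are continuous up to $t=0$, the same holds for $j\le l+1$. Thus $h$ is smooth up to $t=0$.

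The map $(y,t)\mapsto x$ has Jacobian $h_t\det D_y^2h>0$. It is therefore a smooth diffeomorphism onto a one-sided neighbourhood of $\Gamma$. Since $w=t$, this proves (b).

## 7. Analyticity

Now let $f$ be analytic, so that $E$ is analytic in all its arguments.

**Lemma 13.** For some $r_1>0$, the functions $h$, $h_t$ and $th_{tt}$ extend continuously to $\{y\in\mathbb C^{n-1}:|y|\le r_1\}\times[0,r_1]$. The extensions are holomorphic in $y$ and satisfy (17).

*Proof.* Let $\chi$ be a smooth cutoff supported in $Q_r$ and equal to $1$ on $Q_{r/2}$. For a unit vector $e\in\mathbb R^{n-1}$, set
$$\phi(\lambda)=h(y+\lambda\chi e,t)-h(y,t).$$
By §6 and Taylor's formula, $\phi(\lambda)$ has an asymptotic expansion $\sum_{l\ge1}\lambda^l\phi_l$ in $\mathcal C^{2+\alpha}$, with $\phi_l=\chi^l\partial_e^lh/l!$.

The function $h+\phi(\lambda)$ solves the equation obtained from (17) by replacing $y$ with $y+\lambda\chi e$, and each partial derivative $\partial_j$, including $\partial_t$, with
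$$\partial_j-\frac{\lambda\,\partial_j\chi}{1+\lambda\,\partial_e\chi}\,\partial_e .$$
Write this equation as $\mathcal G(\lambda,\phi(\lambda))=0$. Since $\mathcal C^\alpha$ is a Banach algebra, $\mathcal G$ is a holomorphic map from a neighbourhood of $0$ in $\mathbb C\times\mathcal C^{2+\alpha}(Q_r)$ to $\mathcal C^\alpha(Q_r)$. The neighbourhood and the bounds are uniform in $e$. Thus
$$\mathcal G(\lambda,\phi)=L\phi+{\sum}'\lambda^i\mathcal G_{ij}(\phi,\dots,\phi),$$
where $\mathcal G_{ij}$ is $j$-linear with norm at most $M^{i+j}$, and $\sum'$ omits $(i,j)=(0,0)$ and $(0,1)$.

Compare powers of $\lambda$ and use (18). By induction $\|\phi_l\|\le a_l$, where $a(\lambda)=\sum_{l\ge1}a_l\lambda^l$ solves
$$a=C{\sum}'M^{i+j}\lambda^ia^j.$$
This series converges, by the analytic implicit function theorem. Hence
$$|\partial_e^l(h,h_t,th_{tt})|\le C^{l+1}l!\quad\text{on }Q_{r/2},$$
for all $e$ and $l$. Polarization gives bounds of the same form for mixed $y$-derivatives. The Taylor series in $y$ provide the extensions, and (17) persists by the identity theorem. ∎

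In particular $h_0$ is analytic. This completes the proof of (d).

**Lemma 14.** Let $h_0$ be any analytic function near $0$ with $h_0(0)=0$, $Dh_0(0)=0$ and $D^2h_0>0$. Define $h_1>0$ by (16). Then (17) has a solution
$$\hat h=h_0(y)+t\,H(y,t,t^{\gamma-1}),$$
where $H(y,t,\sigma)$ is analytic near $0$ and $H(y,0,0)=h_1(y)$. If $f=f(x)$, then $H$ does not depend on $\sigma$.

*Proof.* We seek $\hat h=h_0+th_1+\phi$. As the unknown we take
$$g=t\phi_{tt}+\nu\phi_t=\sum g_{\beta jl}\,y^\beta t^j\sigma^l,$$
where $\beta$ is a multi-index. If $g$ is the monomial $y^\beta t^j\sigma^l$ and $s=j+(\gamma-1)l$, we recover $\phi$ by
$$\phi_t=\frac g{s+\nu},\qquad\phi=\frac{t\,g}{(s+\nu)(s+1)}.\tag{19}$$
Equation (17) becomes
$$g=\mathcal R(y,t,\sigma,\phi_t,Z),\qquad Z=(\phi,D_y\phi,D_y^2\phi),$$
with $\mathcal R$ analytic near $0$. By (16) and the computation of the coefficient $\nu$ in §6, we have $\mathcal R(y,0,0,\tau,0)=O(\tau^2)$.

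Define
$$\|g\|=\sum|g_{\beta jl}|\binom{|\beta|+2j}{2j}^{-1}r^{|\beta|}\epsilon^{j+l}.$$
This is a Banach algebra norm, because $\binom{a+a'}{b+b'}\ge\binom ab\binom{a'}{b'}$. Series of finite norm converge for $|y_i|\le r/2$, $|t|\le\epsilon/4$ and $|\sigma|\le\epsilon$.

Multiplying a monomial by $t$ and taking $i\le2$ derivatives in $y$ multiplies its norm by at most
$$(2j+2)(2j+1)\,\frac{(|\beta|+2j)!}{(|\beta|+2j+2-i)!}\,r^{-i}\epsilon\le(2j+2)^2r^{-i}\epsilon .$$
Since $s\ge j$, (19) gives $\|\phi_t\|\le\|g\|/\nu$ and $\|Z\|\le C_r\epsilon\|g\|$.

Fix $r$ small. On the ball $\|g\|\le\sqrt\epsilon$, the map $g\mapsto\mathcal R$ has size $O(\epsilon)$ and Lipschitz constant $O(\sqrt\epsilon)$. So it has a fixed point when $\epsilon$ is small. If $f=f(x)$, the variable $\sigma$ never appears. ∎

**Lemma 15.** If $h_0=h(\cdot,0)$, then $h=\hat h$ near the origin.

*Proof.* Let $\phi=h-\hat h$ on the complex domain of Lemma 13, with $r_1$ decreased if needed. Then $\phi(y,0)=0$ and
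$$t\phi_{tt}+(\nu+b)\phi_t=\mathcal P\phi,$$
where $\mathcal P$ is a second order operator in $y$ with bounded coefficients. By (16), $b(0,0)=0$, so we may assume $|b|\le\nu/2$. Since $\phi_t$ is bounded,
$$\phi_t(y,t)=\int_0^1(\mathcal P\phi-b\phi_t)(y,st)\,s^{\nu-1}ds.\tag{20}$$

Let $N_j(r)$ be the supremum of $t^{-j}|\phi_t|$ over $|y|<r$ and $0<t\le r_1$. If $N_{j-1}(r+\delta)<\infty$, then integration in $t$ and Cauchy's estimate give
$$|\mathcal P\phi|\le\frac{C\,N_{j-1}(r+\delta)}{j\,\delta^2}\,t^j\qquad\text{for }|y|<r .$$
The operator $g\mapsto\int_0^1(bg)(y,st)s^{\nu-1}ds$ has norm at most $1/2$ both on $L^\infty$ and on $t^jL^\infty$. Solving (20) by a Neumann series, we obtain
$$N_j(r)\le\frac{C}{j^2\delta^2}\,N_{j-1}(r+\delta),$$
with $C$ independent of $j$. Apply this $j$ times with $\delta=r_1/(2j)$:
$$N_j(r_1/2)\le N_0(r_1)\,\frac{(4Cj^2/r_1^2)^j}{(j!)^2}\le N_0(r_1)\,C_1^j .$$
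So $|\phi_t|\le N_0(r_1)(C_1t)^j$ for every $j$. Hence $\phi=0$ for $|y|<r_1/2$ and $t<1/C_1$. ∎

If $f=f(x)$, Lemmas 14 and 15 show that $h$ extends analytically to a full neighbourhood of $(y,t)=0$. The map $(y,t)\mapsto x$ in (11) is then an analytic diffeomorphism near $0$, and $t(x)$ extends $w$. This proves (c) and completes the proof of Theorem 1. ∎

## 8. The classifications

*Proof of Theorem 2.* If a free boundary is positively curved, then $K$ is its convex side and its points are admissible. The free boundary determines $h_0$. By Lemma 15 it determines $h$, and hence $v$. This proves uniqueness.

For existence, choose coordinates as in §5. Let $h_0$ be the support function of the convex side of the hypersurface, and let $\hat h$ be given by Lemma 14. The first formula in (11), applied to $\hat h$, defines a $C^1$ diffeomorphism from a neighbourhood of $0$ in $\overline{\mathbb H}$ onto a neighbourhood of the base point in the closed outer side.

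Put $v=t^\gamma$ there and $v=0$ on the convex side. Then $v\in C^1$. Reversing the derivation of (12) gives $\det D^2v=fv^q>0$ where $v>0$. The matrix $D^2v$ is positive definite on the tangent spaces of the level sets, because $D_y^2\hat h>0$. Hence $D^2v>0$ where $v>0$.

On each line, $v$ is $C^1$, its zero set is a possibly empty interval, and $v''>0$ elsewhere. So $v$ is convex. Since $Dv=0$ on $K$, we have $\mu_v(K)=0$, and (1) holds.

For a convex body, the local solutions have the same germ at each common boundary point, by uniqueness. By compactness they glue, with $v=0$ inside the body. ∎

*Proof of Corollary 3.* The function $u$ is strictly convex, since $D^2u>0$ away from $0$. Let $K=\partial u(0)$, a compact convex set with more than one point. For $p$ near $K$, the maximum
$$v(p)=\max_{|x|\le r_0}\big(p\cdot x-u(x)\big)$$
is attained at a unique interior point. So $v\in C^1$, $v\ge0$ and $\{v=0\}=K$. Moreover $v$ solves (1) with $q=0$ and
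$$f=1/g(Dv,\ p\cdot Dv-v,\ p).$$
Conversely, the Legendre transform of a solution given by Theorem 2 for this $f$ is a germ of the required kind. So Theorem 1(d) and Theorem 2 give part 1.

For $q=0$ we have $t=\sigma^n$. By Lemmas 14 and 15, $h$ and $h_t$ are analytic in $(y,\sigma)$. Near any direction, after rotating and subtracting a linear function from $u$, (11) gives
$$x=\varrho\,(y,1),\qquad\varrho=\frac{\gamma\sigma}{h_t},\qquad\frac{u(x)}{\varrho}=h-\frac{t\,h_t}{\gamma}.$$
Since $\partial_\sigma\varrho>0$ at $\sigma=0$, the variable $\sigma$ is analytic in $(y,\varrho)=(\theta'/\theta_n,\ r\theta_n)$. This gives part 2.

If $g=g(Du)$, then $h$ is analytic in $(y,t)$. The relation $\varrho^n=\gamma^nt/h_t^n$ then makes $t$ analytic in $(y,\varrho^n)$. So $u/r$ is analytic in $(r^n,\theta)$. By compactness of the sphere, (2) converges uniformly for small $r$. ∎
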